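\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amsthm,amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{claim}{Claim}[section]
\theoremstyle{definition}
\newtheorem{prob}{Problem}

\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\dist}{dist}
\newcommand{\cc}{\mathfrak c}

\begin{document}

\title{The Gap Between Dimensions for Metric Groups and Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is proved that a metrizable topological group of cardinality continuum
with $\ind=0$ and $\dim=n$ exists if and only if $2^{\aleph_0}\ge\aleph_n$.
Completely metrizable spaces with $\ind=0$ and $\dim=n$ are constructed in ZFC
for all $n$, and the least weight of a metrizable space with these dimensions
is shown to be $\aleph_n$. A complete metric space with $\dim>0$ is embedded
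in a zero-dimensional metrizable group.
\end{abstract}

\maketitle

The dimensions $\ind$, $\Ind$, and $\dim$ agree on separable metrizable
spaces, and the last two agree on all metrizable spaces. The first one does
not: Roy~\cite{Roy} constructed a complete metric space with $\ind=0$ and
$\dim=1$, and Kulesza~\cite{Kul} found such a space of weight $\aleph_1$.
Larger gaps have been harder to obtain. Mr\'owka~\cite{Mro1,Mro2} reached the
gap~2 and Kulesza~\cite{Kul2} arbitrary gaps, but they used the hypothesis
$S(\aleph_0)$, which contradicts the continuum hypothesis and whose consistency
was derived by Dougherty~\cite{Dou} from a large cardinal. We know of no
earlier ZFC example with a gap larger than~1.

For metrizable groups, the question goes back to Mishchenko.
Sipacheva~\cite{Sip} proved his criterion for embeddability in a
zero-dimensional metrizable group and proposed an example of a metrizable group
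with $\ind=0$ and $\dim>0$.\footnote{The example, as defined in the 2006
preprint, needs correction. The set $A$ chosen in its second section is
countable, so there are only countably many sets $U_n(\boldsymbol x,t)$. The
space $\nu\mu_0(A)$ is then second countable, and $\ind=0$ implies $\dim=0$.
We do not rely on this example; our proofs include the case $n=1$.}
She asked which values $\dim$ can take on such groups (Problem~6) and
conjectured that their completely metrizable subspaces have $\dim=0$
(Problem~3).

Our main result, Theorem~\ref{groups}, answers the first question for groups
of cardinality $\cc=2^{\aleph_0}$: \emph{the value $n$ occurs if and only if
$\cc\ge\aleph_n$, and the value $\infty$ occurs if and only if
$\cc>\aleph_\omega$.} In the first section, we give a short proof of the
embedding criterion. In the second, we show that a zero-dimensional metrizable
space of weight $\aleph_n$ has $\dim\le n$. The groups are constructed in the
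third section. In the fourth, we prove \emph{in ZFC} that every gap occurs for
completely metrizable spaces and that the bound of the second section is
attained. The fifth section refutes Sipacheva's conjecture.

Several ideas are borrowed. Attaching labels to the points of a cube and
letting them converge over a dense family of walls comes from Mr\'owka's space
$\nu\mu_0$~\cite{Mro1}. Choosing labels from sets of sizes
$\aleph_n,\dots,\aleph_0$, in this order, is the argument of Kuratowski's free
set theorem~\cite{Kur}; Aoki~\cite{Aoki} used it to find locally compact
zero-dimensional spaces with nonzero $n$th cohomology. The upper bound is an
analogue of known bounds for the cohomological dimension of such spaces
(see~\cite{Wie,Aoki}).

All spaces are Hausdorff, and \emph{zero-dimensional} means $\ind=0$. We use
the subspace, countable sum, addition, and product theorems for the dimension
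$\dim$ of metrizable spaces~\cite[Chapter~4]{EngD}. By $C\subset[0,1]$ we
denote the ternary Cantor set, and by $e(a)$, the unit vector of the space
$\ell_1(A)$ corresponding to $a\in A$.

\section{Embeddings in Zero-Dimensional Boolean Groups}

The following theorem is the Boolean version of \cite[Theorem~1.1]{Sip}. As in
that paper, the proof removes closest pairs of letters from a word.

\begin{thm}\label{embed}
Suppose that the topology of an infinite space $X$ is generated by a uniformity
with a countable base of clopen entourages. Then $X$ is homeomorphic to a
closed subspace of a zero-dimensional metrizable Boolean group of the same
weight and cardinality as $X$.
\end{thm}

\begin{proof}
Take a base of symmetric clopen entourages $U_k$ with $U_0=X\times X$ and
$U_{k+1}\circ U_{k+1}\circ U_{k+1}\subset U_k$. By
\cite[Theorem~8.1.10]{EngG}, there is a metric $d\le1$ such that
$\{d<2^{-k}\}\subset U_k\subset\{d\le2^{-k}\}$. The function
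$\delta(x,y)=\inf\{2^{-k}:(x,y)\in U_k\}$ is locally constant off the diagonal,
and $d\le\delta\le2d$.

Let $G$ be the group of finite subsets of $X$ of even cardinality under
symmetric difference. The Graev norm $\|g\|$ is the least sum of the distances
$d(x,y)$ over a partition of $g$ into pairs $\{x,y\}$; it is subadditive. We
shall use the following observation.
\begin{itemize}
\item[$(*)$] Let $g$ and $f$ be finite sets of the same parity, and let
$\|g+f\|$ be less than all distances between distinct points of $g$. Then
$|f|\ge|g|$, and if $|f|=|g|$, then some bijection $g\to f$ moves each point by
at most $\|g+f\|$.
\end{itemize}
Indeed, an optimal partition must pair each point of $g\setminus f$ with a
point of $f\setminus g$.

For $k\in\omega$ and $0<\varepsilon<1$, we set
\[
\|g\|_k=\inf\{\|g+f\|:f\in G,\ |f|\le2k\},\qquad
O_\varepsilon=\{g:\|g\|_k\le\varepsilon^{k+1}\text{ for all }k\}.
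\]
Since $\|g+h\|_{k+l}\le\|g\|_k+\|h\|_l$, we have
$O_\eta+O_\eta\subset O_{2\sqrt\eta}$ for small $\eta$. Thus, the sets
$O_\varepsilon$ form a base at zero of a metrizable group topology. A pair
$\{x,y\}$ belongs to $O_\varepsilon$ if and only if $d(x,y)\le\varepsilon$.
Hence, for a fixed $x_0$, the map $x\mapsto\{x\}+\{x_0\}$ is an embedding. Its
image is closed by $(*)$ and generates $G$, so $G$ has the required weight and
cardinality.

A \emph{reduction} of a set $g$ with $|g|=2K$ is a sequence
$g=g_K\supset\dots\supset g_0=\varnothing$ in which $g_k$ is obtained from
$g_{k+1}$ by deleting a pair with the least value of $\delta$. We denote this
value by $\delta_k$, put $g_k=g$ and $\delta_k=0$ for $k\ge K$, and set
$S_k=\sum_{j\ge k}\delta_j$. Then $\|g+g_k\|\le S_k$. If $k<K$, then, by $(*)$,
two points of $g_{k+1}$ are at a distance at most
$\|g_{k+1}\|_k\le\|g\|_k+S_{k+1}$. Therefore, $S_k\le2\|g\|_k+3S_{k+1}$, whence
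\begin{equation}\label{greedy}
S_k\le2\sum_{j\ge k}3^{j-k}\|g\|_j.
\end{equation}

For $\varepsilon\le1/4$, let $V_\varepsilon$ consist of all $g$ having a
reduction with $\delta_k\le\varepsilon^{k+1}$ for all $k$. Clearly,
$0\in V_\varepsilon\subset O_{2\varepsilon}$. It remains to show that
$V_\varepsilon$ is clopen.

Fix $g$ with $|g|=2K$. Take $\eta\le\varepsilon^{K+1}/4$, any
$g'\in g+O_\eta$, and any reduction of $g'$. We have
$\|g'\|_{K+j}\le\eta^{j+1}$, so \eqref{greedy} gives
$S'_{K+j}\le4\eta^{j+1}\le\varepsilon^{K+j+1}$. Thus, the inequalities
$\delta'_k\le\varepsilon^{k+1}$ hold automatically for $k\ge K$, and
$\|g+g'_K\|\le5\eta$. If $\eta$ is small enough (depending only on $g$), then
$(*)$ yields a bijection $g\to g'_K$, and this bijection preserves $\delta$.
It matches the reductions of $g$ with those of $g'_K$. Hence
$g'\in V_\varepsilon$ if and only if $g\in V_\varepsilon$.
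\end{proof}

\section{Covering Dimension and Weight}

\begin{thm}\label{bound}
If $X$ is a zero-dimensional paracompact space of weight at most $\aleph_n$,
then $\dim X\le n$.
\end{thm}

\begin{proof}
It suffices to show that any clopen cover $\{C_\alpha:\alpha\in I\}$ with
$|I|\le\aleph_n$ has an open refinement in which each point is covered at most
$n+1$ times.

For each $J\subset I$, fix a well-ordering $<_J$ of type $|J|$. We list every
nonempty finite set $\sigma\subset I$ as $\alpha_1,\dots,\alpha_k$ as follows.
Put $J_0=I$. Let $\alpha_l$ be the $<_{J_{l-1}}$-largest element of
$\sigma\setminus\{\alpha_1,\dots,\alpha_{l-1}\}$, and let $J_l$ be the set of
its $<_{J_{l-1}}$-predecessors. Since $|J_l|<|J_{l-1}|$, the set $J_{n+1}$ is
finite if it is defined.

The \emph{head} $h=h(\sigma)$ consists of the first $\min\{k,n+1\}$ elements of
the list. Put $J(h)=J_{n+1}$ if $|h|=n+1$ and $J(h)=\varnothing$ otherwise. The
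sets with head $h$ are precisely the sets between $h$ and $h\cup J(h)$.

We well-order the heads lexicographically, each list preceding its extensions.
If a nonempty set $\tau\subset h\cup J(h)$ does not contain $h$, then $h(\tau)$
precedes $h$. Indeed, if $\alpha_l$ is the first missing element, then the list
of $\tau$ begins with $\alpha_1,\dots,\alpha_{l-1}$ and either stops or
continues with an element of $J_l$. Thus, we can define finite sets
recursively by
\[
\Phi(h)=h\cup J(h)\cup\bigcup\{\Phi(h(\tau)):
\varnothing\ne\tau\subset h\cup J(h),\ h\not\subset\tau\}.
\]

Let $\Delta(S)$ be the union of all simplices with vertices in $S\subset I$. We
construct maps $r_S\colon\Delta(S)\to\Delta(S)$ with the following property:
\emph{if $\sigma\subset S$ has head $h$, then $r_S|_{\Delta(\sigma)}$ is
continuous, depends only on $S\cap\Phi(h)$, and takes values in the
$n$-skeleton of $\Delta(S\cap\Phi(h))$.}

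We use recursion on $h$. Let $h\subset S$ and $\rho=S\cap J(h)$. The map $r_S$
is already defined on the union $L$ of those faces of $\Delta(h\cup\rho)$ which
do not contain $h$. If $\rho=\varnothing$, then $L$ is the boundary of a
simplex of dimension at most $n$, and the map extends because the $n$-skeleton
of a simplex is $(n-1)$-connected. If $\rho\ne\varnothing$, then $L$ is a cone
and hence a retract of $\Delta(h\cup\rho)$, so the map extends again. We choose
one extension for each value of $S\cap\Phi(h)$.

Now take a locally finite partition of unity $\lambda=(\lambda_\alpha)$ with
closed supports contained in the $C_\alpha$. Put
$S(x)=\{\alpha:x\in C_\alpha\}$ and $f(x)=r_{S(x)}(\lambda(x))$. Given $x_0$,
let $\sigma$ be the set of indices of the supports containing $x_0$. Near
$x_0$, we have $\lambda(x)\in\Delta(\sigma)$, and $S(x)\cap\Phi(h(\sigma))$ is
constant, because the $C_\alpha$ are clopen. Hence the barycentric coordinates
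$f_\alpha$ are continuous. The sets $\{f_\alpha>0\}\subset C_\alpha$ form the
required refinement.
\end{proof}

\section{Metrizable Groups with Prescribed Covering Dimension}

\begin{thm}\label{groups}
Let $n$ be a positive integer. A metrizable topological group $G$ of
cardinality $\cc$ with $\ind G=0$ and $\dim G=n$ exists if and only if
$\cc\ge\aleph_n$; it can be chosen Boolean and of weight $\aleph_n$. Such a
group with $\dim G=\infty$ exists if and only if $\cc>\aleph_\omega$.
\end{thm}

The weight of an infinite metrizable space is at most its cardinality, so
necessity follows from Theorem~\ref{bound}. We begin the construction with
notation which is also used in the next section.

Let $T=[0,1]^n$ with the maximum metric. Fix reals $r_0,\dots,r_n$ with
irrational differences. For $i\le n$ and $m\in\omega$, we set
\begin{gather*}
W_{i,m}=\{t\in T:t_l\in r_i+2^{-m}\mathbb Z\text{ for some }l\},\qquad
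u_{i,m}(t)=\dist(t,W_{i,m}),\\
\mu_i(t)=\min\{m:t\in W_{i,m}\}\in\omega\cup\{\infty\};
\end{gather*}
we also put $W_{i,-1}=\varnothing$ and $u_{i,-1}=1$. The closed sets $W_{i,m}$
increase with $m$, and $u_{i,m}\le2^{-m}$. The finitely many components of
$T\setminus W_{i,m}$, which we call \emph{$(i,m)$-cells}, have diameter at most
$2^{-m}$. A point has only $n$ coordinates, so \emph{for each $t$, there is an
$i$ with $\mu_i(t)=\infty$}.

We say that a continuous map $\pi\colon Y\to T$ is \emph{essential} if, for
each $\varepsilon\in(0,1/2)$, any partitions $L_l$ between
$\{\pi_l\le\varepsilon\}$ and $\{\pi_l\ge1-\varepsilon\}$, $l=1,\dots,n$, have
a common point. The identity map of $T$ is essential, and a metrizable space
admitting an essential map has $\dim\ge n$
\cite[Theorems~1.8.1 and~3.2.6]{EngD}.

\begin{lem}\label{essential}
Suppose that $\pi\colon Y\to T$ is essential, $E$ is metrizable,
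$\rho\colon E\to Y$ is continuous, and $X\subset E$. Suppose also that each
closed subset of $E$ disjoint from $X$ misses the image of some continuous
section $s\colon Y\to E$ of $\rho$. Then $\pi\rho|_X$ is essential.
\end{lem}

\begin{proof}
Let $L_l$ be partitions in $X$ for some $\varepsilon$ with empty intersection.
By the lemma on extending partitions from a subspace of a metric space
\cite[Lemma~1.2.9]{EngD}, there are partitions $L'_l$ in $E$ for
$\varepsilon/2$ such that $L'_l\cap X\subset L_l$. Some section $s$ misses
$\bigcap L'_l$. The partitions $s^{-1}(L'_l)$ then show that $\pi$ is not
essential.
\end{proof}

For $x=(x_{i,m})\in C^{(n+1)\times\omega}$ and $t\in T$, we set
\[
s_x(t)=\bigl(t,\ (u_{i,m-1}(t)\,x_{i,m})_{i,m},\
(u_{i,m}(t)\,e(x_{i,m}))_{i,m}\bigr).
\]
Let $E$ be the set of all these points, and let $d$ be the supremum of the
distances between their coordinates. Each $s_x$ is a continuous section of the
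projection $E\to T$.

The point $p=s_x(t)$ determines, and is determined by, $t$ and the numbers
$x_{i,m}$ with $m\le\mu_i(t)$. We call these numbers its \emph{labels}. A label
is \emph{inner} if $m<\mu_i(t)$, and it is a \emph{boundary} label if
$m=\mu_i(t)$. Let $\beta(p)\subset C$ be the finite set of boundary labels
of~$p$.

It is seen from the formula that $p_k\to p$ if and only if the projections to
$T$ converge, each inner label of $p$ eventually equals the corresponding label
of $p_k$, and each boundary label of $p$ is the limit of the corresponding
labels of $p_k$. The labels of a Cauchy sequence stabilize or converge in the
same way, so $E$ is complete. For $Z\subset C$, the set $E_Z$ of points with
all inner labels in $Z$ is closed and has weight at most $|Z|+\aleph_0$.

Assume now that $\cc\ge\aleph_n$. Let $K_\xi$, $\xi<\cc$, list all Cantor sets
in $E$ whose distinct points have disjoint sets $\beta(p)$. By recursion,
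choose $p_\xi\in K_\xi$ and $a_\xi\in C$ so that all the sets $\beta(p_\xi)$
and $\{a_\xi\}$ are pairwise disjoint and $\{a_\xi:\xi<\omega\}$ is dense
in~$C$. This is possible, because fewer than $\cc$ numbers have been used
before each step, and each of them excludes at most one point of $K_\xi$. Put
$A_i=\{a_\xi:\xi<\omega_i\}$, $A=A_n$, and
\[
X=\{p\in E_A:\beta(p)=\varnothing\text{ or }p=p_\xi\text{ for some }\xi\}.
\]
The space $X$ has weight at most $\aleph_n$. Moreover,
\begin{equation}\label{thin}
\beta(p)\cap A=\varnothing\quad\text{and}\quad
\beta(p)\cap\beta(q)=\varnothing\qquad\text{for distinct }p,q\in X.
\end{equation}

\begin{lem}\label{entourages}
The metric uniformity of $X$ has a countable base of clopen entourages.
\end{lem}

\begin{proof}
Let $U_m$ consist of the pairs $(p,q)\in X\times X$ for which there are an $i$
and an $(i,m)$-cell $V$ containing the projections of both points such that,
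for all $j\le n$ and $l\le m$,
\begin{enumerate}
\item[(a)] the $(i,l)$-labels of $p$ and $q$ are equal;
\item[(b)] if $\overline V\cap W_{j,l}=\varnothing$, then their $(j,l)$-labels
are equal;
\item[(c)] if $\overline V\cap W_{j,l-1}=\varnothing$, then their
$(j,l)$-labels have the same first $m$ ternary digits.
\end{enumerate}
Conditions (b) and (c) are clopen over $\overline V$, and (a) is clopen
over~$V$. Thus, $U_m$ is open.

If $(p,q)\in U_m$, then $d(p,q)\le2^{1-m}$. Indeed, in a coordinate not
controlled by (b) or (c), the factor $u$ is at most $2^{-m}$ on $V$, and in the
other coordinates, it varies by at most $2^{-m}$.

Conversely, $U_m$ contains all pairs at a sufficiently small distance. The
function $\max_iu_{i,m}$ has a positive minimum $\gamma$ on $T$. Given $p$ over
$t$, take $i$ with $u_{i,m}(t)\ge\gamma$ and the cell $V$ containing $t$. There
are finitely many cells, so the factors $u$ of all coordinates involved in
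(a)--(c) are bounded below at $t$ by a positive constant depending only on $m$.
Hence every $q$ close enough to $p$, uniformly in $p$, lies over $V$ and
satisfies (a)--(c).

Finally, let $(p_k,q_k)\in U_m$ converge to $(p,q)\in X\times X$. We may assume
that $i$ and $V$ do not depend on $k$. Let $t$ and $t'$ be the projections of
$p$ and $q$, and let $l=\min\{\mu_i(t),\mu_i(t')\}$. If $l>m$, then
$t,t'\in V$, and (a)--(c) pass to the limit. If $l\le m$, then, by (a), the
points $p$ and $q$ have the same $(i,l)$-label. It is a boundary label for one
of them, so it is not in $A$, and hence it is a boundary label for both. By
\eqref{thin}, $p=q$. Thus, $U_m$ is closed.
\end{proof}

In the next two lemmas, $F$ is a closed subset of $E$ disjoint from $X$.

\begin{lem}\label{pierce}
For each countable $Z\subset A$, there is a countable set $N(Z)\subset C$ which
meets $\beta(p)$ for every $p\in F\cap E_Z$.
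\end{lem}

\begin{proof}
Call a set \emph{pierced} if some countable subset of $C$ meets $\beta(p)$ for
all its points $p$. The Polish space $F\cap E_Z$ is a countable union of
$G_\delta$-sets on which all the $\mu_i$ are constant, and
$\beta(p)\ne\varnothing$ on it. Suppose that one of these sets is not pierced.
Removing all its pierced open subsets, we obtain a nonempty Polish space $P$ in
which no nonempty open set is pierced. In particular, $P$ has no isolated
points.

The boundary labels are continuous on $P$, so the relation
$\beta(p)\cap\beta(q)\ne\varnothing$ is closed in $P\times P$. It has empty
interior, since otherwise a single $\beta(p)$ would pierce a nonempty open set.
By Mycielski's theorem, a meager relation on a nonempty perfect Polish space
admits a Cantor set of pairwise unrelated points \cite[Theorem~19.1]{Kec}.
Thus, $K_\xi\subset P$ for some $\xi$, and $p_\xi\in F\cap X$, which is
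impossible.
\end{proof}

\begin{lem}\label{section}
There is an $x$ such that $s_x(T)\cap F=\varnothing$.
\end{lem}

\begin{proof}
For $j\le n$, fix a family $\mathcal Z_j$ of $\aleph_j$ countable subsets of
$A_j$ which includes all finite subsets and is cofinal among the countable
ones. (Such a family exists by induction on $j$, because $\omega_j$ is regular.)

We treat the indices $i=n,n-1,\dots,0$ in turn. For each $i$, we choose
$x_{i,0},x_{i,1},\dots\in A_i$ and then a set $Z_{i,\infty}\in\mathcal Z_i$
containing all of them. We write $Z_{i,m}=\{x_{i,l}:l<m\}$ for finite $m$ and
$Z(t)=\bigcup_iZ_{i,\mu_i(t)}$. Thus, $s_x(t)\in E_{Z(t)}$.

For $i\ge1$, we choose $x_{i,m}\in A_i$ outside all the sets
\[
N\bigl(Z^0\cup\dots\cup Z^{i-1}\cup Z_{i,m}\cup Z_{i+1,m_{i+1}}\cup\dots\cup
Z_{n,m_n}\bigr),\qquad Z^j\in\mathcal Z_j,\quad m_j\le\infty.
\]
Their union has cardinality at most $\aleph_{i-1}$, so this is possible.
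Whatever the subsequent choices are, we have
\begin{equation}\label{free}
x_{i,\mu_i(t)}\notin N(Z(t))\qquad\text{if $i\ge1$ and $\mu_i(t)<\infty$.}
\end{equation}

For $i=0$, we choose $x_{0,m}$ so that $s_x(W_{0,m})$ misses $F$; this set does
not depend on the $x_{0,l}$ with $l>m$. Suppose that this has been done for
smaller $m$. For $t\in W_{0,m}$ and $c\in C$, let $p(t,c)$ be the point
$s_x(t)$ obtained by putting $x_{0,m}=c$. It depends continuously on $(t,c)$,
because $u_{0,m}$ vanishes on $W_{0,m}$. Hence the set
\[
K=\{c\in C:p(t,c)\in F\text{ for some }t\in W_{0,m}\}
\]
is compact. If $p(t,c)\in F$, then $\mu_0(t)=m$ by the induction hypothesis,
and $c\in N(Z(t))$ by Lemma~\ref{pierce} and \eqref{free}. There are only
countably many sets $Z(t)$. Therefore, $K$ is countable and hence nowhere dense
in $C$, and we can take $x_{0,m}\in A_0\setminus K$.

It remains to consider points $t$ with $\mu_0(t)=\infty$. For them,
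$s_x(t)\notin F$ by Lemma~\ref{pierce} and \eqref{free}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{groups}]
Lemmas~\ref{essential} and~\ref{section} give $\dim X\ge n$. In particular,
$|X|=\cc$, because a metrizable space with fewer points has $\dim=0$. By
Lemma~\ref{entourages} and Theorem~\ref{embed}, $X$ lies in a zero-dimensional
metrizable Boolean group $G_n$ of cardinality $\cc$ and weight at most
$\aleph_n$. By Theorem~\ref{bound}, $\dim G_n=n$ and the weight is exactly
$\aleph_n$. If $\cc>\aleph_\omega$, then all the $G_n$ exist, and their product
has $\ind=0$ and $\dim=\infty$.
\end{proof}

\section{Metrizable Spaces with Prescribed Covering Dimension}

If no group is required, then the labels need not be real numbers, and the
assumption on $\cc$ can be dropped.

\begin{thm}\label{spaces}
For each positive integer $n$, there exist
\begin{enumerate}
\item[\upshape(a)] a completely metrizable space with $\ind=0$ and $\dim=n$;
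\item[\upshape(b)] a metrizable space of weight $\aleph_n$ with $\ind=0$ and
$\dim=n$.
\end{enumerate}
The weight in \textup{(b)} is the least possible.
\end{thm}

Topological sums then give examples with $\dim=\infty$. The last assertion
follows from Theorem~\ref{bound}.

Both spaces are obtained as $X=Y_{n+1}$ from a sequence
$T=Y_0\leftarrow Y_1\leftarrow\dots\leftarrow Y_{n+1}$. Suppose that $Y=Y_i$
and its projection $\pi\colon Y\to T$ have been constructed. Fix a metric on
$Y$, and write $u_m=u_{i,m}\circ\pi$ and $\mu=\mu_i\circ\pi$. We use a subset
$H$ of the unit ball of a Banach space, a set $B\subset H$, and a set $A$ of
maps $Y\to H\setminus B$, of one of two types:
\begin{enumerate}
\item[I.] $H=[0,1]$, $B=\{0\}$, and the maps in $A$ are 1-Lipschitz;
\item[II.] $H$ is an isometric copy of $\kappa^\omega$ with the usual
ultrametric, and the maps in $A$ are constant.
\end{enumerate}
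We require that
\begin{enumerate}
\item[(D)] each closed subset of $Y\times H$ disjoint from $Y\times B$ misses
the graph of some $a\in A$.
\end{enumerate}
Let $E$ be the set of all points
\[
\bigl(y,\ (u_{m-1}(y)h_m)_{m\in\omega},\ (u_m(y)e(a_m))_{m\in\omega}\bigr),
\]
where $y\in Y$, $a_m\in A$, $h_m\in H$, and $h_m=a_m(y)$ for $m<\mu(y)$. We
give $E$ the product topology. Let $Y_{i+1}\subset E$ consist of the points for
which $\mu(y)=\infty$ or $h_{\mu(y)}\in B$. If $\mu$ has the constant value $m$
on a set $S\subset Y$, then the part of $Y_{i+1}$ over $S$ is homeomorphic to
\begin{equation}\label{pieces}
S\times A^m\times B\quad(m<\infty)\qquad\text{or}\qquad
S\times A^\omega\quad(m=\infty),
\end{equation}
where $A$ is discrete.

\begin{lem}\label{dimension}
The space $X$ has $\dim X=n$.
\end{lem}

\begin{proof}
Consider the $i$th step, and let $F\subset E$ be closed and disjoint from
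$Y_{i+1}$. Any sequence $(a_m)$ in $A$ defines a continuous section $Y\to E$,
with $h_m=a_m(y)$ for all $m$. We choose the $a_m$ successively so that the
section misses $F$ over $\pi^{-1}(W_{i,m})$.

Given $a_0,\dots,a_{m-1}$, putting $h_m=h$ defines a continuous map
$\pi^{-1}(W_{i,m})\times H\to E$. The preimage of $F$ is closed in $Y\times H$.
It contains no $(y,h)$ with $\mu(y)<m$ by the previous choices, and no $(y,h)$
with $\mu(y)=m$ and $h\in B$ by the definition of $Y_{i+1}$. Thus, (D) provides
$a_m$. Over $\{\mu=\infty\}$, the section lies in $Y_{i+1}$, so it misses $F$
everywhere. Applying Lemma~\ref{essential} $n+1$ times, we obtain
$\dim X\ge n$.

Let $R=\bigcup_{i,m}(r_i+2^{-m}\mathbb Z)$, and let $T_k$ be the set of points
of $T$ with exactly $k$ coordinates in $R$. Fixing these coordinates and their
values, we split $T_k$ into countably many relatively closed sets with
$\dim=0$, on each of which all the $\mu_i$ are constant. By \eqref{pieces} and
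the product and countable sum theorems, the part of $X$ over $T_k$ has
$\dim\le0$. There are $n+1$ such parts, so $\dim X\le n$.
\end{proof}

\begin{lem}\label{zero}
The space $X$ is zero-dimensional.
\end{lem}

\begin{proof}
Let $p\in X$ lie over $t\in T$. We show by induction on $j$ that $p$ has clopen
neighborhoods in $X$ with arbitrarily small images in $Y_j$.

For $j=0$, take $i$ with $\mu_i(t)=\infty$. Consider the points which lie over
the $(i,m)$-cell containing $t$ and have the same $a_0,\dots,a_m$ at the $i$th
step as $p$. They form an open set. A limit point of this set with
$\mu_i=l\le m$ would have $h_l=a_l(y)\notin B$, so the set is closed in $X$.

Suppose that the assertion holds for $Y_j$, and let $y_0$ be the image of $p$
in $Y_j$. Put $l=\mu(y_0)$. A basic neighborhood of the image of $p$ in
$Y_{j+1}$ is given by a neighborhood of $y_0$, the values of finitely many
$a_m$ with $m<l$, and, if $l<\infty$, a neighborhood of the value of $h_l$.
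Take a clopen neighborhood $O$ of $p$ with small image in $Y_j$. On $O$, these
$a_m$ are locally constant and $h_l$ is continuous. This suffices if $l=\infty$
or the step is of type~II, since $\kappa^\omega$ is zero-dimensional.

For type~I, we have $h_l(p)=0$. Given $\varepsilon>0$, we may assume that the
image of $O$ lies within $\varepsilon/2$ of $y_0$. Define $\hat h$ on $O$ to be
$0$ where $\mu=l$ and $a_l(y_0)$ where $\mu>l$. By the Lipschitz condition,
$|\hat h-h_l|\le\varepsilon/2$. The function $\hat h$ is locally constant on
the open set $\{\mu>l\}$. Near every other point of $O$, we have
$h_l<\varepsilon/2$ and hence $\hat h<\varepsilon$. Therefore,
$\{\hat h<\varepsilon\}$ is a clopen neighborhood of $p$ on which
$h_l<2\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{spaces}]
(a) At each step, we use type~I and take all 1-Lipschitz maps $Y\to(0,1]$
for~$A$. Condition (D) for a closed set $F$ is witnessed by
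$a(y)=\min\{1,\frac12\dist((y,0),F)\}$, where $Y\times H$ carries the maximum
metric. The set $E$ is closed in
$Y\times\mathbb R^\omega\times\ell_1(A)^\omega$, and $E\setminus Y_{i+1}$ is
the union of the $F_\sigma$-sets $\{u_m(y)=0,\ u_{m-1}(y)h_m\ne0\}$. Thus, each
step preserves complete metrizability.

(b) For $i=0$, we use type~I and the constants $1/k$. Condition (D) holds
because $T$ is compact, and $Y_1$ is Polish. We keep the following induction
hypothesis for $i\ge1$: \emph{$Y_i$ has weight less than $\omega_i$ and is a
union of fewer than $\omega_i$ completely metrizable subspaces.}

For $i\ge1$, we use type~II with $\kappa=\omega_i$ and the familiar spaces of
sequences associated with stationary sets (cf.~\cite{FK}). Take disjoint
stationary sets $S,S'\subset\kappa$ of ordinals of cofinality $\omega$. For
$\delta\in S$, fix a strictly increasing sequence $c_\delta$ with supremum
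$\delta$. Put
\[
A=\{c_\delta:\delta\in S\},\qquad B=\{c\in\kappa^\omega:\sup c\notin S\}.
\]
The set $B$ is a union of $\kappa$ sets of the form $\{c:\sup c=\gamma\}$,
which are $G_\delta$. So the induction hypothesis for $Y_{i+1}$ follows from
\eqref{pieces}.

It remains to verify (D). Suppose that a closed set $F$ contains a point
$(y_\delta,c_\delta)$ for every $\delta\in S$. Some completely metrizable
$M\subset Y_i$ contains $y_\delta$ for stationarily many $\delta$. Fix a
complete metric on $M$ and a base of size less than $\kappa$ containing $M$.
Call a pair $(U,\sigma)$, where $U$ is in the base and
$\sigma\in\kappa^{<\omega}$, \emph{rich} if the set
$\{\delta\in S:y_\delta\in U,\ \sigma\subset c_\delta\}$ is stationary. The
pair $(M,\varnothing)$ is rich.

By the pressing down lemma, given a rich pair $(U,\sigma)$, an ordinal
$\gamma<\kappa$, and an integer $k\ge1$, we can choose a rich pair
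$(U',\sigma')$ such that $\overline{U'}\subset U$, the diameter of $U'$ is less
than $1/k$, and $\sigma'$ properly extends $\sigma$ and has a term larger
than~$\gamma$. The ordinals $\delta$ such that $\sigma'\in\delta^{<\omega}$
whenever $\sigma\in\delta^{<\omega}$ and $\gamma<\delta$ contain a closed
unbounded set. Take such a $\delta$ in $S'$, and iterate the choice along a
sequence of ordinals $\gamma$ cofinal in $\delta$. The resulting rich pairs
converge to a point $(y,c)\in F$ with $\sup c=\delta$. Hence $F$ meets
$Y_i\times B$.
\end{proof}

\section{A Complete Subspace of a Zero-Dimensional Group}

\begin{thm}\label{complete}
There is a complete metric space $X$ with $\dim X>0$ which is homeomorphic to a
closed subspace of a zero-dimensional metrizable Boolean group.
\end{thm}

The \emph{segments of level $m$} are the sets
$Q=[k5^{-m},(k+1)5^{-m}]\subset[0,1]$. Each is divided into five segments
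$Q^1,\dots,Q^5$ of the next level. The \emph{intervals of rank $m$} are the
\emph{middle} intervals $Q^2\cup Q^3\cup Q^4$ and the \emph{vertex} intervals
$[v-2\cdot5^{-m-1},v+2\cdot5^{-m-1}]$, where $v=k5^{-m}\in[0,1]$. The parity of
$k$ depends only on $v$. A point $t\in(0,1)$ of the form $k5^{-m}$ is an
endpoint of exactly one interval $I$, and it is interior to exactly one
interval of the same rank as $I$. When $t$ is understood, we denote the latter
interval by $I^*$.

We define a tree of \emph{nodes} $(Q,\sigma)$. Here $Q$ is a segment of level
$m$, and $\sigma$ assigns a label in $C$ to each interval of rank less than $m$
containing $Q$. We use pairwise disjoint Bernstein subsets $D_0$, $D_1$, and
$A_{Q,\sigma}$ of $C$, one set $A_{Q,\sigma}$ for each node. (There are $\cc$
disjoint Bernstein sets, and each is nonmeager in every nonempty open set.) The
root is $([0,1],\varnothing)$. The children of $(Q,\sigma)$ retain $\sigma$ and
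have the forms
\[
(Q^1,s),\quad(Q^2,s,a),\quad(Q^3,a),\quad(Q^4,a,s'),\quad(Q^5,s').
\]
Here $a\in A_{Q,\sigma}$ labels the middle interval, and $s$ and $s'$ label the
left and right vertex intervals. A vertex interval takes its labels in $D_0$ or
$D_1$ according to the parity of its center.

Let $X$ be the set of infinite branches of this tree. A branch $p$ determines a
point $t=t(p)$ and labels $\sigma_p(I)$. All intervals with $t$ in their
interior are labeled. An interval with endpoint $t$ is labeled or not according
to the side from which the branch approaches $t$. Put
$w_I(t)=\dist(t,\mathbb R\setminus I)$ and
\[
\varphi_I(p)=\Bigl(w_I(t)+\sum_Jw_J(t)\,|\sigma_p(I)-\sigma_p(J)|\Bigr)
e(\sigma_p(I))
\]
if $I$ is labeled, where $J$ ranges over the labeled intervals of the same
rank; otherwise, put $\varphi_I(p)=0$. If $I$ is labeled and has rank $m$, then
$0<\|\varphi_I(p)\|\le5^{-m}$. We metrize $X$ by the supremum $d$ of
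$|t(p)-t(q)|$ and all $\|\varphi_I(p)-\varphi_I(q)\|$. The branches through a
node of level $m$ form a set of diameter at most $2\cdot5^{-m}$.

We have $p_k\to p$ if and only if $t(p_k)\to t(p)$, each label of $p$ is
eventually the corresponding label of $p_k$, and, when $t(p)$ is an endpoint of
an unlabeled interval $I$, the $I$-labels of those $p_k$ which have one tend to
$\sigma_p(I^*)$. Since the label sets of $I$ and $I^*$ are disjoint, each set
$\{p:\sigma_p(I)=a\}$ is clopen.

The space $X$ is complete. Indeed, if a Cauchy sequence has $t(p_k)\to t$, then
the labels of the intervals with $t$ in their interior stabilize. If $t$ is an
endpoint of $I$, then either the $I$-labels stabilize or
$\varphi_I(p_k)\to0$. The limit labels form a branch, because in the endpoint
case all labeled intervals of rank larger than that of $I$ are vertex
intervals, whose label sets do not depend on the earlier labels.

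\begin{lem}\label{entourages2}
The metric uniformity of $X$ has a countable base of clopen entourages.
\end{lem}

\begin{proof}
Let $I$ be an interval of rank $m$ labeled at $p$. The \emph{$I$-type} of $p$
consists of the following data:
\begin{enumerate}
\item[(i)] $\sigma_p(I)$;
\item[(ii)] the labels of all intervals of smaller rank containing $I$ in their
interior;
\item[(iii)] if the center of a vertex interval $I$ is an endpoint of an
interval $K$, the \emph{reduced label} of $K$. This is $\sigma_p(K)$ if it is
defined and differs from $\sigma_p(K^*)$ in the first $m$ ternary digits, and a
blank otherwise.
\end{enumerate}
The $I$-type is locally constant on the open set where it is defined. Let $U_m$
consist of the pairs having the same $I$-type for some $I$ of rank $m$. This
set is open.

Every interval of smaller rank which meets $I$ occurs in (ii) or (iii), and a
blank means that $\|\varphi_K\|\le5^{-m}+3^{-m}$. It follows that
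$d\le4\cdot3^{-m}$ on $U_m$. Conversely, each $p$ has an $I$ of rank $m$ with
$w_I(t(p))\ge5^{-m-1}/2$. For this $I$, all nonblank labels in the type have
$\|\varphi\|$ bounded below by a positive constant depending only on $m$. Hence
$U_m$ contains all pairs at a sufficiently small distance.

Suppose that $p_k\to p$ and $q_k\to q$, where $p_k$ and $q_k$ have the same
$I$-type. If $I$ is labeled at $p$ or $q$, then the common label stabilizes, so
$I$ is labeled at both points, and their $I$-types agree.

Otherwise, $t(p)$ and $t(q)$ are endpoints of $I$. Let $J$ and $J'$ be the
intervals of rank $m$ containing them in their interiors. The common labels
converge to $\sigma_p(J)=\sigma_q(J')$. If $J$ and $J'$ are middle intervals,
then this label determines the node of level $m$, and so $J=J'$. If they are
vertex intervals, then $J=J'$ by parity; moreover, $p$ and $q$ pass through the
same node of level $m$, because $p_k$ and $q_k$ do. In both cases, $p$ and $q$
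have the same $J$-type. Thus, $U_m$ is closed.
\end{proof}

To estimate the dimension, we follow a branch of exceptional nodes, as in
\cite{Kul,Lev}. Let $\Omega=C^\omega$; ``almost everywhere'' (a.e.) means
outside a meager set. We call $Z\subset\Omega$ \emph{negligible} if there are
meager sets $M_\rho\subset\Omega$, $\rho\in C^{<\omega}$, such that each
element of $Z$ is a concatenation $\rho\tau$ with $\tau\in M_\rho$. The
negligible sets form a $\sigma$-ideal containing the meager sets. If the
sections $\{\tau:s\tau\in Z\}$ are negligible for almost all $s\in C$, then so
is~$Z$.

\begin{lem}\label{negligible}
If $D$ is a Bernstein set, $Z\subset\Omega$ is Borel, and $Z\cap D^\omega$ is
negligible, then $Z$ is meager.
\end{lem}

\begin{proof}
It suffices to show that $O\cap D^\omega$ is not negligible for any nonempty
basic open set $O$. Given sets $M_\rho$, we choose $\tau_0,\tau_1,\dots\in D$
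successively. At step $j$, we have a basic open set in the space of tails
$(\tau_j,\tau_{j+1},\dots)$, initially $O$, and countably many dense open sets
in this space. We add to the latter a sequence of dense open sets whose
intersection misses $M_{\tau|j}$, and we shrink the basic set into one of the
dense sets. By the Kuratowski--Ulam theorem, there is a $\tau_j\in D$ in the
first factor of the basic set at which all the dense sets have dense sections.
We pass to these sections. With the usual bookkeeping, each dense set is
eventually used. Then $\tau\in O\cap D^\omega$, and no tail of $\tau$ lies in
the corresponding set $M_{\tau|j}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{complete}]
By Theorem~\ref{embed} and Lemma~\ref{entourages2}, we only need to show that
$\dim X>0$. Let $\chi\colon X\to\{0,1\}$ be continuous.

The \emph{left end} of a node consists of the branches through it which always
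continue into $Q^1$. They are parametrized by the sequences $\tau\in D^\omega$
of subsequent vertex labels, where $D$ is $D_0$ or $D_1$. The \emph{right end}
is defined similarly. A node is \emph{tame} if there is a Borel function
$\gamma\colon\Omega\to\{0,1\}$ which agrees with $\chi$ on each of the two ends
outside a negligible set of parameters.

Suppose that all children of a node $(Q,\sigma)$ are tame, with functions
$\gamma^1_s$, $\gamma^2_{s,a}$, $\gamma^3_a$, $\gamma^4_{a,s'}$, and
$\gamma^5_{s'}$. We shall prove that the node is tame. Below, $s$, $a$, and
$s'$ range over their label sets.

If $a_j\to s$, then the point with parameter $\tau$ in the left end of
$(Q^2,s,a_j)$ converges to the point with parameter $\tau$ in the right end of
$(Q^1,s)$. There is a similar convergence between $Q^2$ and $Q^3$. By
Lemma~\ref{negligible},
\begin{equation}\label{walls}
\gamma^2_{s,a_j}\to\gamma^1_s\ \text{ a.e. if }a_j\to s,\qquad
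\gamma^2_{s_j,a}\to\gamma^3_a\ \text{ a.e. if }s_j\to a.
\end{equation}
A \emph{box} is a nonempty basic open set $N\times O\subset C\times\Omega$. For
$\varepsilon\in\{0,1\}$, it is an \emph{$\varepsilon$-box} if
$\gamma^3_a=\varepsilon$ a.e.\ on $O$ for all $a\in N$. A $0$-box and a $1$-box
are disjoint, since $A_{Q,\sigma}$ is dense.

\begin{claim}\label{boxes}
If, for nonmeagerly many $s\in N$, the function $\gamma^1_s$ equals
$\varepsilon$ on a nonmeager subset of $O$, then the box $N\times O$ contains
an $\varepsilon$-box. The same holds for $\gamma^5_{s'}$.
\end{claim}

Take such an $s$ and a basic open set $O_0\subset O$ on which
$\gamma^1_s=\varepsilon$ a.e. There is a box $N_s\times O_s\subset N\times O_0$
with $s\in N_s$ such that $\gamma^2_{s,a}=\varepsilon$ a.e.\ on $O_s$ for all
$a\in N_s$. Otherwise, we could list the basic open subsets $O_j$ of $O_0$,
each infinitely often, and choose $a_j\to s$ with
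$\gamma^2_{s,a_j}\ne\varepsilon$ on a nonmeager subset of $O_j$. Almost every
point of $O_0$ would then satisfy $\gamma^2_{s,a_j}\ne\varepsilon$ for
infinitely many $j$, contrary to \eqref{walls}.

There are countably many boxes, so a nonmeager set of labels $s$ shares one box
$N_1\times O'$. This set is dense in some basic open $N'\subset N_1$. By the
second part of \eqref{walls}, $N'\times O'$ is an $\varepsilon$-box. The
argument for $\gamma^5_{s'}$ is symmetric, and the claim is proved.

The hypothesis of the claim holds in every box for some $\varepsilon$. Thus,
the $0$-boxes and $1$-boxes together cover a dense open subset of
$C\times\Omega=\Omega$. Let $\Gamma$ be the indicator of the union of the
$1$-boxes. If $N\times O$ is an $\varepsilon$-box, then the claim for
$1-\varepsilon$ shows that $\gamma^1_s=\varepsilon$ a.e.\ on $O$ for almost all
$s\in N$. By the Kuratowski--Ulam theorem, $\gamma^1_s=\Gamma(s,\cdot)$ a.e.\
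for almost all $s$. Likewise, $\gamma^5_{s'}=\Gamma(s',\cdot)$ a.e.\ for almost
all $s'$. Hence $\Gamma$ witnesses that $(Q,\sigma)$ is tame.

If the root were not tame, there would be an infinite branch of nontame nodes.
But $\chi$ is constant on the branches through a sufficiently deep node of this
branch, and such a node is tame. So the root is tame. By
Lemma~\ref{negligible}, $\chi$ cannot equal $0$ on $\{t=0\}$ and $1$ on
$\{t=1\}$. These disjoint closed sets are therefore not separated by a clopen
set.
\end{proof}

\section{Concluding Remarks}

For metrizable spaces, Theorems~\ref{bound} and~\ref{spaces} determine in ZFC
which values of $\dim$ are compatible with $\ind=0$ at each weight $\aleph_n$.
For groups, Theorem~\ref{groups} is a complete answer only at cardinality
$\cc$, and without assumptions on $\cc$, it gives only the gap~1. The
obstacle is property~\eqref{thin}. It makes the entourages closed by letting a
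boundary label determine the point, and our proof that $\dim X\ge n$ under this
restriction uses real labels. We have not been able to remove the assumption
$\cc\ge\aleph_n$ by allowing larger groups.

\begin{prob}
Is there, in ZFC, a metrizable group with $\ind=0$ and $\dim\ge2$?
\end{prob}

By Theorem~\ref{bound}, under the continuum hypothesis, such a group must have
weight greater than $\cc$.

The group in Theorem~\ref{complete} is not complete, so Problem~2 of~\cite{Sip}
is not settled here. Its zero-dimensional case reads as follows.

\begin{prob}
Does every completely metrizable group with $\ind=0$ have $\dim=0$?
\end{prob}

Finally, the two parts of Theorem~\ref{spaces} use different spaces.

\begin{prob}
Is there, in ZFC, a completely metrizable space of weight $\aleph_n$ with
$\ind=0$ and $\dim=n$ for each $n\ge2$?
\end{prob}

\begin{thebibliography}{99}

\bibitem{Aoki} K. Aoki, \emph{On cohomology of locally profinite sets},
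arXiv:2411.05995.

\bibitem{Dou} R. Dougherty, \emph{Narrow coverings of $\omega$-ary product
spaces}, Ann. Pure Appl. Logic \textbf{88} (1997), 47--91.

\bibitem{EngG} R. Engelking, \emph{General Topology}, Heldermann, Berlin, 1989.

\bibitem{EngD} R. Engelking, \emph{Theory of Dimensions, Finite and Infinite},
Heldermann, Lemgo, 1995.

\bibitem{FK} W. G. Fleissner and K. Kunen, \emph{Barely Baire spaces}, Fund.
Math. \textbf{101} (1978), 229--240.

\bibitem{Kec} A. S. Kechris, \emph{Classical Descriptive Set Theory}, Springer,
New York, 1995.

\bibitem{Kul} J. Kulesza, \emph{An example in the dimension theory of
metrizable spaces}, Topology Appl. \textbf{35} (1990), 109--120.

\bibitem{Kul2} J. Kulesza, \emph{New properties of Mrowka's space $\nu\mu_0$},
Proc. Amer. Math. Soc. \textbf{133} (2005), 899--904.

\bibitem{Kur} K. Kuratowski, \emph{Sur une caract\'erisation des alephs}, Fund.
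Math. \textbf{38} (1951), 14--17.

\bibitem{Lev} M. Levin, \emph{A remark on Kulesza's example}, Proc. Amer. Math.
Soc. \textbf{128} (2000), 623--624.

\bibitem{Mro1} S. Mr\'owka, \emph{Small inductive dimension of completions of
metric spaces}, Proc. Amer. Math. Soc. \textbf{125} (1997), 1545--1554.

\bibitem{Mro2} S. Mr\'owka, \emph{Small inductive dimension of completions of
metric spaces.~II}, Proc. Amer. Math. Soc. \textbf{128} (2000), 1247--1256.

\bibitem{Roy} P. Roy, \emph{Nonequality of dimensions for metric spaces},
Trans. Amer. Math. Soc. \textbf{134} (1968), 117--132.

\bibitem{Sip} O. V. Sipacheva, \emph{Nonequality of dimensions for metric
groups}, arXiv:math/0606146.

\bibitem{Wie} R. Wiegand, \emph{Sheaf cohomology of locally compact totally
disconnected spaces}, Proc. Amer. Math. Soc. \textbf{20} (1969), 533--538.

\end{thebibliography}

\end{document}
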